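\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\An}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sd}{\mathcal{S}}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Moving point defects of the harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic map heat flow from $\R^3$ or $\T^3$ to $\Sp$ is locally well-posed for data with point defects, without any symmetry assumption. Such data are dense in the energy space $H^1(\T^3,\Sp)$. Exactly one weak solution satisfies the local energy inequality. Its defects move along $C^1$ curves, it is the limit of the Ginzburg--Landau approximation, and it is stable under perturbations of small energy. We also find the law of motion of a defect to first order. In particular, every homogeneous datum near $x/|x|$ has a unique flow, which is an expander with its defect at a point $b\sqrt t$.
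\end{abstract}
\maketitle

\section{Introduction}

\subsection{Weak solutions and the uniqueness problem}
For maps $u:\R^3\times[0,T)\to\Sp\subset\R^3$ the harmonic map heat flow reads
\begin{equation}\label{HF}
u_t-\Delta u=|\na u|^2u,\qquad u(0)=u_0 .
\end{equation}
It is the basic model for the relaxation of a nematic liquid crystal. Global weak solutions were constructed by Chen \cite{Chen} and by Chen and Struwe \cite{CS}. Coron \cite{Coron} showed that they are not unique, and Struwe asked whether his monotonicity formula \cite{Struwe} singles out one of them.

Germain and Rupflin \cite{GR} studied this question for equivariant selfsimilar solutions and found a dividing line. Roughly speaking, uniqueness holds when the singular equator map minimises energy, and fails when it does not. The negative half of this picture has been developed by Germain, Ghoul and Miura \cite{GGM} and by Li \cite{Li}.

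Much less is known about the positive half. The uniqueness theorems of Koch and Lamm \cite{KL}, Wang \cite{Wang} and Lin and Wang \cite{LW10} concern solutions that are smooth at positive times. Those of \cite{GR,GGM} use a symmetry which pins the singularity at the origin. We know of no uniqueness theorem that allows a singularity to persist and to move.

\subsection{Point defects}
For $\Sp$-valued maps in three dimensions such singularities cannot be avoided. Smooth maps are not dense in $H^1$, and energy minimisers have isolated singular points \cite{SU}. By Brezis, Coron and Lieb \cite{BCL}, a minimiser looks near each of them like a \emph{hedgehog} $R\,x/|x|$, with $R\in O(3)$. These are the point defects of liquid crystals.

Subtracting two solutions with such defects does not give a useful estimate. The potential $|\na(x/|x|)|^2=2/|x|^2$ is eight times the one that Hardy's inequality controls. Moreover, the derivative of a hedgehog with respect to its position is not in $H^1_{loc}$.

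\subsection{Obtained results: existence and uniqueness}
We consider data that are regular away from a discrete set, and close to a hedgehog at all small scales near each point of this set. For them we prove the following, on a time interval determined by the scale of the data (Theorem \ref{T1}).
\begin{itemize}
\item Exactly one weak solution satisfies the local energy inequality. Competing solutions are not assumed to have any regularity or symmetry.
\item The singular set of this solution consists of one curve for each initial defect. At each positive time it has exact hedgehogs as tangent maps.
\end{itemize}
The solution remains unique until its regularity scale tends to zero, as happens when two defects collide (Theorem \ref{T2}). We make no claim beyond that time.

\subsection{Obtained results: stability and the law of motion}
Theorem \ref{T3} shows that the solution is stable under arbitrary small perturbations of the data in $H^1$, even ones that create infinitely many new singular points. Theorem \ref{T4} gives the position of a defect to first order. It is the boundary value of a solution of the heat equation on a half-line with Neumann condition.

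\subsection{Implications for selfsimilar expanders}
Every homogeneous datum close to $x/|x|$ has a unique flow, which is therefore an expander. This is a form of the uniqueness statement of \cite{GR} that needs neither equivariance nor an assumption of selfsimilarity.

It also settles which solution is the right one in examples of Coron's type. Let $\psi$ be a M\"obius transformation of $\Sp$ that is close to the identity but is not a rotation. Then $\psi(x/|x|)$ is a time-independent weak solution which violates the local energy inequality. In the unique solution that satisfies the inequality, the defect leaves the origin like $\sqrt t$.

\subsection{Related results and ideas of the proof}
Hardt and Lin \cite{HL} proved that the defects of minimisers are stable under perturbation of the boundary values. The motion of defects was analysed formally by Pismen and Rubinstein \cite{PR}. Deruelle and Lamm \cite{DL} constructed weak expanders without symmetry. In general the local energy inequality does not force a small singular set: even stationary harmonic maps can be singular in codimension two \cite{JLY}.

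The proof has two parts. First we show that every competing solution stays close to a hedgehog at all scales. This uses the degree bound and the balancing condition of \cite{BCL}, the ball construction of Jerrard \cite{Jerrard} and Sandier \cite{Sandier}, and cone splitting as in \cite{White,CHN}.

Then we describe the solution on a family of nested spheres, each with its own centre and its own rotation of the target. In these variables the position of the defect drops out of the equations, and stationarity becomes a boundary condition at radius zero. Uniqueness follows from an energy estimate.

\section{Statement of the results}

\subsection{The class of solutions}
We work on $\R^3$. Maps on a flat torus $\T^3$ are regarded as periodic maps.

\begin{defi}
A map $u:\R^3\times[0,T)\to\Sp$ is a \emph{suitable solution} with datum $u_0$ if
$$\sup_{x}\int_0^{T'}\!\!\int_{B_1(x)}|u_t|^2+|\na u|^2<\infty\qquad\text{for all }T'<T,$$
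if it solves \eqref{HF} weakly, and if it has the following two properties.
\begin{enumerate}
\item[(i)] For almost every $t$ and all $X\in C_c^\infty(\R^3,\R^3)$,
\begin{equation}\label{S1}
\int \tfrac12|\na u|^2\dv X-\partial_iu\cdot\partial_ju\,\partial_iX^j\,dx=\int u_t\cdot(X\cdot\na u)\,dx .
\end{equation}
\item[(ii)] For all $0\le\theta\in C_c^\infty(\R^3\times[0,T))$,
\begin{equation}\label{S2}
\iint\theta|u_t|^2+u_t\cdot(\na\theta\cdot\na u)-\tfrac12\theta_t|\na u|^2\le\tfrac12\int\theta(\cdot,0)|\na u_0|^2 .
\end{equation}
\end{enumerate}
\end{defi}

Together, \eqref{S1} and \eqref{S2} form the local energy inequality of \cite{Feldman,GGM}. It is the standard hypothesis under which weak solutions satisfy Struwe's monotonicity formula.

\subsection{Data with point defects}
Write $\om=x/|x|$ and $\An=\{\frac12\le|x|\le2\}$. Fix a number $\Lambda$ larger than $1+\sup|x|^k|\na^k\om|$ for $1\le k\le4$.

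\begin{defi}
Let $\delta,\ell>0$. A map $u_0:\R^3\to\Sp$ belongs to $\D(\delta,\ell)$ if it is $C^4$ outside a set $Z$ whose points have mutual distances at least $40\ell$, and if:
\begin{enumerate}
\item[(i)] for each $z\in Z$ and each $0<r\le8\ell$ there is $R\in O(3)$ with
$$\|u_0(z+r\,\cdot)-R\om\|_{C^4(\An)}\le\delta;$$
\item[(ii)] $\ell^k|\na^ku_0(x)|\le\Lambda$ for $1\le k\le4$ whenever $\dist(x,Z)\ge\ell$.
\end{enumerate}
\end{defi}

There is no smallness assumption on $u_0$. A map on $\T^3$ that is smooth except for finitely many exact hedgehogs lies in $\D(\delta,\ell)$ for every $\delta>0$ and all small $\ell$.

Such maps are dense in $H^1(\T^3,\Sp)$. Indeed, maps that are smooth off a finite set are dense \cite{BZ}. Around a singular point choose a small ball for which $r\int_{\partial B_r}|\na u|^2$ is small, and extend the boundary values homogeneously. In a much smaller ball insert a rescaled extension whose singularities are exact hedgehogs, and smooth the two interfaces.

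\subsection{Existence and uniqueness}
The Ginzburg--Landau approximation of \eqref{HF} is the bounded solution of
\begin{equation}\label{GL}
\partial_tu_\eps-\Delta u_\eps=\eps^{-2}(1-|u_\eps|^2)u_\eps,\qquad u_\eps(0)=u_0 .
\end{equation}

\begin{thm}\label{T1}
There are constants $\delta_0,c>0$ such that the following holds for every $\ell>0$ and $u_0\in\D(\delta_0,\ell)$, with $T=c\ell^2$.
\begin{enumerate}
\item[(i)] There is a suitable solution $u$ on $[0,T)$ with datum $u_0$. As $\eps\to0$, we have $u_\eps\to u$ and $\na u_\eps\to\na u$ in $L^2_{loc}(\R^3\times[0,T))$.
\item[(ii)] Every suitable solution with datum $u_0$ agrees with $u$ as long as both are defined.
\item[(iii)] For $t>0$ the map $u$ is smooth except along curves $a_z(t)$, $z\in Z$. They satisfy $|a_z(t)-z|\le C\sqrt t$ and are $C^1$ on $(0,T)$. There are $R_z(t)\in O(3)$ such that, locally uniformly in $t\in(0,T)$,
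$$u(a_z(t)+r\,\cdot,t)\to R_z(t)\om\quad\text{in }C^4(\An)\text{ as }r\to0 .$$
\end{enumerate}
\end{thm}

\begin{thm}\label{T2}
The solution of Theorem \ref{T1} extends to a suitable solution on an interval $[0,T^*)$, on which (ii) still holds and on which the singular set and tangent maps are as described in (iii). Either $T^*=\infty$, or $u(t)\in\D(\delta_0,\ell')$ implies $c\ell'^2\le T^*-t$.
\end{thm}

\subsection{Stability in the energy space}

\begin{thm}\label{T3}
Let $u_0\in\D(\delta_0,\ell)$ be a map on $\T^3$, and let $u$ and $T$ be as in Theorem \ref{T1}. Let $u^k$ be any suitable solutions on $\T^3\times[0,T)$ whose data converge to $u_0$ in $H^1(\T^3)$. Then $u^k(t)\to u(t)$ in $H^1(\T^3)$ for every $t\in(0,T)$. For large $k$, the map $u^k(t)$ has exactly one singular point near each $a_z(t)$ and no others.
\end{thm}

\subsection{The motion of a defect}
Let $P$ denote the orthogonal projection of $\R^3$ onto $\om^\perp$.

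\begin{thm}\label{T4}
Suppose that $\|u_0(r\,\cdot)-\om\|_{C^4(\An)}\le\delta\le\delta_0$ for all $r>0$. Then $T^*=\infty$, and the position of the defect is
\begin{equation}\label{law}
a(t)=-\frac{3}{8\pi^{3/2}\sqrt t}\int_{\R^3}Pu_0(x)\,e^{-|x|^2/4t}\,\frac{dx}{|x|}+o(\delta)\sqrt t .
\end{equation}
Here $o(\delta)/\delta\to0$ as $\delta\to0$, uniformly in $u_0$ and $t$. If $u_0=\psi(\om)$ is homogeneous, then $u$ is a selfsimilar expander and $a(t)=b\sqrt t$, where
$$b=-\frac{3}{4\pi^{3/2}}\int_{\Sp}P\psi\,d\om+o(\delta).$$
\end{thm}

For a M\"obius transformation $\psi=\om+sPe+O(s^2)$, with $e$ a unit vector, this gives $b=-2\pi^{-1/2}se+o(s)$. So the defects do move, and \eqref{S1} cannot be dropped from Theorem \ref{T1}(ii).

\medskip
\textbf{Notation.} We write $f\lesssim g$ if $f\le Cg$ with an absolute constant $C$. By scaling we take $\ell=1$ unless stated otherwise, and we set $\varrho(x)=\min(\dist(x,Z),1)$.

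\section{Preliminaries}

\subsection{Monotonicity and partial regularity}
For $z_0=(x_0,t_0)$ and $t<t_0$ put
$$G_{z_0}=\frac{e^{-|x-x_0|^2/4(t_0-t)}}{(4\pi(t_0-t))^{3/2}},\qquad
\Phi(z_0;t)=(t_0-t)\int|\na u(t)|^2G_{z_0}\,dx .$$
For a hedgehog, $\Phi=1$ if $x_0$ is its centre. By rearrangement, $\Phi\le1$ for all other $x_0$.

Taking $\theta=(t_0-t)G_{z_0}$ and $X=\na\theta$ in \eqref{S1} and \eqref{S2} gives Struwe's formula. There is a set of \emph{good times}, of full measure and containing $0$, such that for all $z_0$ and all good $s<t<t_0$
\begin{equation}\label{mono}
\Phi(z_0;t)+\frac12\int_s^t\!\!\int\frac{|(x-x_0)\cdot\na u+2(\tau-t_0)u_t|^2}{t_0-\tau}\,G_{z_0}\,dx\,d\tau\le\Phi(z_0;s).
\end{equation}

We use the partial regularity theorem of Feldman \cite{Feldman} and Chen, Li and Lin \cite{CLL}, combined with the estimates of \cite{Struwe} for smooth solutions.

\begin{lemma}\label{epsreg}
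There is $\eps_0>0$ with the following property. If $u$ is suitable, $\rho^2\le t_0<T$ and
$$\eps:=\rho^{-3}\int_{t_0-\rho^2}^{t_0}\int_{B_\rho(x_0)}|\na u|^2\le\eps_0,$$
then $u$ is smooth near $z_0$, and $\rho^k|\na^ku(z_0)|\le C_k\sqrt\eps$ for all $k\ge1$. The singular set of $u$ has zero three-dimensional parabolic Hausdorff measure.
\end{lemma}

In particular, for almost every $t$ the slice $\Sigma_t$ of the singular set has $\mathcal H^1(\Sigma_t)=0$.

\subsection{Short times, away from the defects}

\begin{lemma}\label{init}
Let $u$ be suitable with datum in $\D(\delta,1)$, $\delta\le1$. For $0<t_0\le2$,
\begin{equation}\label{entropy}
\Phi(z_0;0)\le1+C\delta+Ct_0,\qquad \Phi(z_0;0)\le Ct_0/\varrho(x_0)^2 .
\end{equation}
There is $c_0>0$ such that $u$ is smooth where $0<t\le c_0\varrho^2$, and in this region
\begin{equation}\label{short}
\varrho^k|\na^k(u(t)-u_0)|\lesssim(t/\varrho^2)^{1/4},\qquad 0\le k\le3 .
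\end{equation}
\end{lemma}

\begin{proof}
Both bounds in \eqref{entropy} follow from
$$|\na u_0|^2\le\Lambda^2+\sum_{z\in Z}(2+C\delta)|x-z|^{-2}\,1_{B_1(z)} .$$
Apply \eqref{mono} with centre $(x,2t)$, and then Lemma \ref{epsreg} with $\rho=\sqrt t$. This gives $|\na u(x,t)|\lesssim1/\varrho(x)$ wherever $t/\varrho^2$ is small. In that region \eqref{HF} is a heat equation with bounded right-hand side, and $\varrho^k|\na^ku_0|\lesssim1$ for $k\le4$. The $L^p$ and Schauder estimates up to $t=0$ give rescaled bounds in the parabolic class $C^{3+1/2}$, and \eqref{short} follows.
\end{proof}

\subsection{A defect has density at least one}
Let $\Sd$ be the set of points $z_0$, with $0<t_0<T$, such that $\Phi(z_0;t)\ge1$ for all good $t<t_0$. It is relatively closed and consists of singular points.

\begin{lemma}\label{degree}
Let $I\subset(0,T)$ be an interval of positive length and $B$ a ball. Suppose that $u$ is smooth near $\partial B\times I$ and has nonzero degree on $\partial B$. Then $\Sd$ meets $B\times\{t\}$ for every $t\in I$.
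\end{lemma}

\begin{proof}
Since $\Sd$ is closed, we may assume that $t$ is a good time at which \eqref{S1} holds, $\mathcal H^1(\Sigma_t)=0$ and $m:=\|u_t(t)\|_{L^2(B)}<\infty$. Put
$$\Theta(x,r)=r^{-1}\int_{B_r(x)}|\na u(t)|^2 .$$

Let $\sigma>0$ be small. Cover $\Sigma_t\cap B$ by finitely many disjoint closed balls that meet $\Sigma_t$ and have total radius less than $\sigma^2$. Their degrees add up to a nonzero number. Expand a ball of nonzero degree. Whenever two balls meet, replace them by one that contains both and whose radius is the sum of the two radii. Continue until the total radius is $\sigma$.

On a sphere of nonzero degree, $\int|\na u|^2\ge8\pi$. So the final balls carry energy at least $8\pi(\sigma-\sigma^2)$. One of them, $B_{r_\sigma}(x_\sigma)$, has $r_\sigma\le\sigma$ and $\Theta(x_\sigma,r_\sigma)\ge8\pi(1-\sigma)$.

Radial vector fields in \eqref{S1} give
$$\partial_r\Theta(x,r)\ge-2r^{-2}\int_{B_r(x)}|u_t|\,r|\na u|\ge-2mr^{-1/2}\Theta^{1/2}.$$
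Hence $\Theta^{1/2}+2m\sqrt r$ is nondecreasing in $r$. A limit point $x_*\in B$ of the $x_\sigma$ therefore satisfies $\liminf_{r\to0}\Theta(x_*,r)\ge8\pi$.

The Gaussian is a superposition of indicator functions of balls, and $\Theta\equiv8\pi$ for a hedgehog. Thus $\liminf_{s\downarrow0}\Phi((x_*,t+s);t)\ge1$. For good $t'<t$, apply \eqref{mono} between $t'$ and $t$ and let $s\downarrow0$. This gives $\Phi((x_*,t);t')\ge1$.
\end{proof}

\section{The monotonicity approach: structure of the singular set}

Fix $0<\eta<1/10$. For a point $z_0$ and $r>0$ let
$$I_r=[\max(t_0-r^2,t_0/2),\,t_0].$$
We say that $u$ is \emph{close at $(z_0,r)$} if it is smooth near $(x_0+r\An)\times I_r$ and there is $R\in O(3)$ with
$$\|u(x_0+r\,\cdot,t)-R\om\|_{C^3(\An)}\le\eta\qquad\text{for all }t\in I_r .$$

\begin{lemma}\label{descent}
For each $K\ge1$ there is $\eps=\eps(\eta,K)>0$ with the following property. Let $u$ be suitable, $z_0\in\Sd$ and $r\le K\sqrt{t_0}$. Assume that
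$$\Phi((x,t);0)\le1+\eps\qquad\text{for all }x\in\R^3,\ t\in[t_0/2,2t_0].$$
If $u$ is close at $(z_0,2r)$, then it is close at $(z_0,r)$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $\eps_k\to0$. Translate $z_0$ to $(0,0)$ and rescale $r$ to $1$. We obtain solutions $u_k$ whose initial times tend to some $t_*\in[-\infty,-K^{-2}]$.

Put $t_1=-1/(4K^2)$. By closeness at scale $2$ and Lemma \ref{degree}, there are points $(x_k,t_1)\in\Sd$ with $|x_k|\le2$. We may assume that $x_k\to x_1$.

With either centre $(0,0)$ or $(x_k,t_1)$, the quantity $\Phi$ stays between $1$ and $1+\eps_k$. So the integrals in \eqref{mono} tend to zero for both centres. The entropy bound gives local bounds on $\int|\na u_k(t)|^2$, uniformly up to $t=0$. Together with \eqref{mono} it also bounds $\partial_tu_k$ in $L^2_{loc}$ for $t<0$. Hence a subsequence converges weakly in $H^1_{loc}(\R^3\times(t_*,0))$ to a map $U$ with
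$$(x\cdot\na+2t\partial_t)U=0\quad\text{for }t<0,\qquad (x_1\cdot\na+2t_1\partial_t)U=0\quad\text{for }t<t_1 .$$
The commutator of these two vector fields is $\pm(x_1\cdot\na+4t_1\partial_t)$. It also annihilates $U$, so $U_t=0$ for $t<t_1$. The first equation then shows that $U=\psi(\om)$ for all $t_*<t<0$.

By closeness at scale $2$, the map $\psi$ is $C^2$ and has degree $\pm1$. Therefore
$$1\le\frac1{8\pi}\int_{\Sp}|\na\psi|^2=\Phi_U((0,0);t).$$
On the other hand, $\Phi_{u_k}((0,0);t)\le1+\eps_k$ for almost every $t$. Lower semicontinuity forces equality. So $\na u_k\to\na U$ strongly in $L^2_{loc}$, and $\psi$ is conformal or anticonformal of degree $\pm1$.

We also have $\Phi_U((x,0);t)\le1$ for all $x$, with equality at $x=0$. Differentiating in $x$ gives $\int_{\Sp}|\na\psi|^2\om=0$. Unless $\psi$ is an isometry, $|\na\psi|^2$ is a strictly monotone function of $e\cdot\om$ for some $e\ne0$, and then this integral is nonzero. Thus $U$ is a hedgehog.

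The uniform energy bounds extend the strong convergence up to $t=0$. Lemma \ref{epsreg} now gives smooth convergence near $\An\times[\max(-1,t_*/2),0]$. So $u_k$ is close at scale $1$ for large $k$, a contradiction.
\end{proof}

\begin{prop}\label{structure}
Given $\eta$, there are $\delta,c>0$ with the following property. Let $u$ be suitable on $[0,T)$, $T\le c$, with datum in $\D(\delta,1)$. For $t>0$, the singular set of $u$ equals $\Sd$ and consists of continuous curves $a_z$, $z\in Z$, with $|a_z(t)-z|\lesssim\sqrt t$. For all $t\in[0,T)$ and $0<r\le4$ there is $R\in O(3)$ with
\begin{equation}\label{close}
\|u(a_z(t)+r\,\cdot,t)-R\om\|_{C^3(\An)}\le\eta .
\end{equation}
\end{prop}

\begin{proof}
For small $c$ and $\delta$, Lemma \ref{init} shows that $u$ is smooth outside the balls $B_1(z)$ and has degree $\pm1$ on their boundaries. By Lemma \ref{degree}, for each $z\in Z$ and $t_0\in(0,T)$ there is a point $z_0=(x_0,t_0)\in\Sd$ with $x_0\in B_1(z)$. The second bound in \eqref{entropy} gives $|x_0-z|\lesssim\sqrt{t_0}$.

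Let $K$ be large and $K\sqrt{t_0}\le r\le4$. By \eqref{short} and the assumption on $u_0$, the map $u(x_0+r\,\cdot,t)$ lies within $C(\delta+K^{-1/2})$ of one hedgehog in $C^3(\An)$, for all $t\le t_0$. Choose $K$, and then $\delta$, so that this is at most $\eta/2$. Decrease $\delta$ and $c$ further so that $K\sqrt c\le1$ and the first bound in \eqref{entropy} is at most $1+\eps(\eta,K)/2$.

Then $u$ is close at $(z_0,r)$ for $K\sqrt{t_0}\le r\le4$. By Lemma \ref{descent} and induction, it is close for all $0<r\le4$. In particular $x_0$ is the only singular point in $B_1(z)$ at time $t_0$, and we call it $a_z(t_0)$. The curve is continuous because $\Sd$ is closed.
\end{proof}

\section{Properties of the associated system on moving spheres}

In this section $u$ is a solution as in Proposition \ref{structure}, and $\eta$ is smaller than an absolute constant. We fix one defect $a=a_z$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Sp,d\om)$, at fixed $r$ and $t$.

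\subsection{The equations}
The linearisation of $\Delta u+|\na u|^2u$ at $\om$ acts on fields $V\perp\om$ by
$$JV=P\Delta V+\frac2{r^2}V=V_{rr}+\frac2rV_r+\frac1{r^2}LV .$$
Here $L$ is the connection Laplacian of $T\Sp$ plus the identity. If $Y$ is a spherical harmonic of degree $j\ge1$, then $L$ has the eigenvalue $2-j(j+1)$ on $\na Y$ and on $\om\times\na Y$; compare \cite{KO}. So the tangent fields on $\Sp$ split orthogonally into
$$E_1=\{Pe:e\in\R^3\},\qquad E_2=\{e\times\om:e\in\R^3\},\qquad E_3,$$
with $L=0$ on $E_1\oplus E_2$ and $-L\ge4$ on $E_3$.

For $0<r\le4$ we choose a centre $A(r,t)\in\R^3$ and a matrix $R(r,t)\in O(3)$ such that
\begin{equation}\label{gauge}
u(A+r\om,t)=R\,v(r\om,t),\qquad v=w+\sqrt{1-\smash{|w|^2}}\,\om,\qquad w(r\,\cdot,t)\in E_3 .
\end{equation}
These are six equations for $(A/r,R)$. At a hedgehog their derivative is the isomorphism $(e,e')\mapsto Pe-e'\times\om$ onto $E_1\oplus E_2$. By \eqref{close} and the implicit function theorem there is a unique solution near that of the hedgehog, and $|A-a(t)|\lesssim\eta r$. It is smooth for $t>0$. By Lemma \ref{init}, the derivatives used below are continuous up to $t=0$.

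Define the vectors $\beta$, $\Omega$, $\Xi$, $\Gamma$ by
$$\beta=A_r,\qquad R^{-1}R_r=\Omega\times,\qquad R^{-1}R_t=\Xi\times,\qquad \Gamma=r^{-2}(r^2\Omega)_r .$$
Collect the scale-invariant derivatives in
$$p=(\beta,\ r\Omega,\ w,\ r\na w),\qquad q=(p,\ r\beta_r,\ r^2\Omega_r,\ r^2\na^2w,\ rA_t,\ r^2\Xi,\ r^2w_t).$$
From \eqref{close} and \eqref{HF} we get $r^2|u_t|\lesssim\eta$. Differentiating the six equations then gives
\begin{equation}\label{small}
|q|\lesssim\eta\qquad\text{pointwise}.
\end{equation}
In particular the spheres $A+r\Sp$ are nested and foliate a punctured ball around $a(t)$. From $|A-a|\lesssim r$ and $|A_t|\lesssim1/r$ we also get $|a(t)-a(s)|\lesssim|t-s|^{1/2}$.

In the coordinates $y=r\om$, the derivatives $R^{-1}\partial_{x_i}u$ and $R^{-1}u_t$ are $D_iv$ and $D_tv$, where
$$D_i=\widetilde D_i-\frac{\om_i\,\beta_j\widetilde D_j}{1+\beta\cdot\om},\qquad \widetilde D_i=\partial_{y_i}+\om_i\,\Omega\times,\qquad D_t=\partial_t+\Xi\times{}-A_t\cdot D .$$
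So \eqref{HF} becomes $D_tv=D_iD_iv+|Dv|^2v$. Multiplied by $r^2$, this is a smooth relation between $\om$ and $q$ which holds at $q=0$. Note that $A$ and $R$ enter only through their derivatives.

To first order, with $R=I+\xi\times$, we have $u=\om-PA/r+\xi\times\om+w$. Applying $\partial_t-J$ to this variation gives the linear part of the relation. Hence
$$-\frac1rP(A_t-\beta_r)+(\Xi-\Gamma)\times\om+(w_t-Jw)=\frac1{r^2}\mathcal N(\om,q),$$
where $\mathcal N$ is smooth and vanishes to second order at $q=0$. Projecting onto $E_1$, $E_2$ and $E_3$ gives
\begin{equation}\label{sys}
A_t=\beta_r+N_1,\qquad \Xi=\Gamma+N_2,\qquad w_t=Jw+N_3,
\end{equation}
where, by \eqref{small},
\begin{equation}\label{NL}
r|N_1|+r^2|N_2|+r^2\|N_3\|\lesssim\eta\|q\| .
\end{equation}
We also have the identities
\begin{equation}\label{compat}
\beta_t=\partial_rA_t,\qquad \Omega_t=\Xi_r+\Omega\times\Xi .
\end{equation}

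\subsection{Behaviour at the defect}

\begin{lemma}\label{rellich}
Let $m=(r+\eps)^{-2}$ with $\eps\ge0$, and let $\vp(r)$ be Lipschitz with compact support in $(0,\infty)$. If $w(r\,\cdot)\in E_3$ for all $r$, then
\begin{multline*}
\int\vp^2m\big(\|w\|^2+r^2\|\na w\|^2+r^4\|\na^2w\|^2\big)dr\\
\lesssim\int\vp^2m\,r^4\|Jw\|^2dr+\int\vp'^2m\,r^2\big(\|w\|^2+r^2\|\na w\|^2\big)dr .
\end{multline*}
\end{lemma}

\begin{proof}
Put $s=\log r$, $\mu=rm$ and $f=r^2Jw=w_{ss}+w_s+Lw$. Then $|\mu_s|\le\mu$. Testing with $-\vp^2\mu w$ and integrating in $s$ gives
$$\int\vp^2\mu\big(\|w_s\|^2-\langle Lw,w\rangle\big)=\int\big(\vp^2(\mu-\mu_s)-2\vp\vp_s\mu\big)\langle w,w_s\rangle-\vp^2\mu\langle f,w\rangle .$$
Since $-L\ge4$, we have $2|\langle w,w_s\rangle|\le\frac12(\|w_s\|^2-\langle Lw,w\rangle)$. So the term containing $\mu-\mu_s$ can be absorbed, and this bounds the derivatives up to order one. For the second derivatives we use
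\begin{multline*}
\int\vp^2\mu\|f-w_s\|^2=\int\vp^2\mu\big(\|w_{ss}\|^2+\|Lw\|^2-2\langle Lw_s,w_s\rangle\big)\\
-2\int(\vp^2\mu)_s\langle w_s,Lw\rangle,
\end{multline*}
together with Young's inequality and the ellipticity of $L$.
\end{proof}

The next lemma is where stationarity provides a boundary condition at $r=0$.

\begin{lemma}\label{finite}
For almost every $t$,
$$\int_0^3\|q\|^2\frac{dr}{r^2}\lesssim1+\int_{B_4(z)}|u_t|^2\,dx .$$
\end{lemma}

\begin{proof}
Put $g(r)=r\|u_t(A+r\om,t)\|$, so that $\int_0^3g^2\,dr\lesssim\int_{B_4(z)}|u_t|^2$. We have
$$r^2D_tv=-rPA_t+r^2\Xi\times\om+r^2w_t+O(\eta|q|).$$
Orthogonality, \eqref{sys} and \eqref{NL} therefore give
\begin{equation}\label{f1}
r|A_t|+r^2|\Xi|+r^2\|w_t\|+r|\beta_r|+r^2|\Gamma|+r^2\|Jw\|\lesssim rg+\eta\|q\| .
\end{equation}

Let $B$ be the ball of radius $r$ centred at $A(r,t)$, with outer normal $\nu$. Equation \eqref{S1} and the conservation law $\dv(u\times\na u)=u\times u_t$ hold across the defect. They give
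$$\int_{\partial B}\tfrac12|\na u|^2\nu-\partial_\nu u\cdot\na u=-\int_Bu_t\cdot\na u,\qquad
\int_{\partial B}u\times\partial_\nu u=\int_Bu\times u_t .$$
Since $|\na u|\lesssim1/|x-a|$, the right-hand sides are $O(\int_0^rg)$ and $O(r\int_0^rg)$ respectively.

On $\partial B$ the tangential derivative of $u$ is $r^{-1}R\,\na_{\Sp}v$, and
$$rR^{-1}\partial_\nu u=F+O(|q|^2),\qquad F:=-P\beta+r\Omega\times\om+rw_r .$$
Up to errors $O(\eta\|q\|)$, the first boundary integral is therefore
$$\int_{\Sp}(1+\dv_{\Sp}w)\,\om-F\,d\om=\frac{8\pi}3\beta .$$
Here we used $\int(\dv_{\Sp}w)\om=-\int w=0$ and $\int w_r=0$. Similarly, up to errors $O(\eta r\|q\|)$, the second is
$$\pm rR\int_{\Sp}\om\times F\,d\om=\pm\frac{8\pi}3r^2R\,\Omega .$$
We conclude that
\begin{equation}\label{f2}
|\beta|+r|\Omega|\lesssim\int_0^rg+\eta\|q\| .
\end{equation}

Let $\vp$ equal $1$ on $[0,2]$ and vanish for $r\ge3$, and let $m=(r+\eps)^{-2}$ with $\eps>0$. Since $q$ and $m$ are bounded, a cut-off at $r=0$ shows that Lemma \ref{rellich} applies to this $\vp$. Combining it with \eqref{f1}, \eqref{f2} and Hardy's inequality $\int r^{-2}(\int_0^rg)^2\le4\int g^2$, we find
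$$\int\vp^2m\|q\|^2dr\lesssim1+\int_0^3g^2dr+\eta^2\int\vp^2m\|q\|^2dr .$$
The last term is finite and can be absorbed. Let $\eps\to0$, and use \eqref{small} on $[2,3]$.
\end{proof}

\subsection{Comparison of two solutions}
Consider two solutions as above, each written in its own variables \eqref{gauge}. A bar denotes the difference of corresponding quantities at the same $(r,\om,t)$. Put
$$\E_\vp(t)=\int\vp^2\big(|\bar\beta|^2+r^2|\bar\Omega|^2+r^2\|\bar w_r\|^2-\langle L\bar w,\bar w\rangle\big)dr .$$
This is comparable to $\int\vp^2\|\bar p\|^2dr$.

\begin{prop}\label{compare}
There is an absolute $\kappa>0$ such that, for every Lipschitz function $\vp$ on $[0,\infty)$ that vanishes for $r\ge3$,
\begin{equation}\label{main}
\frac{d}{dt}\E_\vp+\kappa\int\vp^2\|\bar q\|^2\frac{dr}{r^2}\le C\int\vp'^2\|\bar p\|^2dr .
\end{equation}
The inequality holds in integrated form on subintervals of $[0,T)$.
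\end{prop}

\begin{proof}
Suppose first that $\vp$ vanishes near $0$. By \eqref{small}, the differences $\bar N_i$ satisfy \eqref{NL} with $\bar q$ in place of $q$, and $|\overline{\Omega\times\Xi}|\lesssim\eta\|\bar q\|/r^3$. Using \eqref{compat} and integrating by parts in $r$, we obtain
\begin{equation}\label{ibp}
\begin{split}
\frac12\frac d{dt}\E_\vp=&-\int(\vp^2\bar\beta_r+2\vp\vp'\bar\beta)\cdot\bar A_t
-\int r^2(\vp^2\bar\Gamma+2\vp\vp'\bar\Omega)\cdot\bar\Xi\\
&-\int r^2\langle\vp^2J\bar w+2\vp\vp'\bar w_r,\bar w_t\rangle
+\int\vp^2r^2\,\bar\Omega\cdot\overline{\Omega\times\Xi}.
\end{split}
\end{equation}
Put $H=|\bar\beta_r|^2+r^2|\bar\Gamma|^2+r^2\|J\bar w\|^2$. Inserting \eqref{sys} gives
\begin{equation}\label{e1}
\frac12\frac d{dt}\E_\vp+\int\vp^2H\lesssim\int\eta\,\vp^2\frac{\|\bar q\|^2}{r^2}+|\vp\vp'|\frac{\|\bar q\|}r\|\bar p\| .
\end{equation}

Next we apply Hardy's inequalities
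$$\int\frac{f^2}{r^2}\le4\int f'^2,\qquad \int\frac{f^2}{r^4}\le\frac49\int\frac{f'^2}{r^2}$$
to $\vp\bar\beta$ and $\vp r^2\bar\Omega$ respectively, and Lemma \ref{rellich} with $\eps=0$ to $\bar w$. This controls all components of $\bar q$ except the time derivatives, which we read off from \eqref{sys}. The result is
$$\int\vp^2\frac{\|\bar q\|^2}{r^2}\lesssim\int\vp^2H+\int\vp'^2\|\bar p\|^2+\eta^2\int\vp^2\frac{\|\bar q\|^2}{r^2}.$$
For small $\eta$, this and \eqref{e1} give \eqref{main}.

For general $\vp$, multiply by a function that rises linearly from $0$ to $1$ on $[\sigma,2\sigma]$. The additional error is at most $C\int dt\int_\sigma^{2\sigma}\|\bar q\|^2r^{-2}dr$. It tends to zero with $\sigma$, by Lemma \ref{finite}.
\end{proof}

\section{The energy approach: proofs of Theorems \ref{T1} and \ref{T2}}

Fix $\eta$ as in the last section, and take $\delta_0$ and $c$ from Proposition \ref{structure}. We may decrease them, and we assume that the first bound in \eqref{entropy} is at most $3/2$ for $t_0\le2c$.

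\subsection{Proof of (ii): uniqueness}
Let $u^1,u^2$ be suitable solutions with the same datum, defined beyond some time $T'<c$. Proposition \ref{structure} applies to both. Put $d=u^1-u^2$ and
$$\zeta=\sup\{|d|+|\na d|:\ \dist(x,Z)\ge1,\ 0\le t\le T'\},$$
which is finite by Lemma \ref{init}.

Fix $z\in Z$. For $2\le r\le3$, the implicit function theorem used in \eqref{gauge} gives $\|\bar p\|\lesssim\zeta$. The two sets of variables coincide at $t=0$. So \eqref{main}, with $\vp=1$ on $[0,2]$, yields
\begin{equation}\label{u1}
\int_0^{T'}\!\!\int_0^2\|\bar q\|^2\frac{dr}{r^2}\,dt\lesssim T'\zeta^2 .
\end{equation}
Integration in time gives
$$|\bar A|\le\int_0^t|\bar A_t|,\qquad |\bar R|\lesssim\int_0^t|\bar\Xi| .$$
For the second bound, differentiate $R^1(R^2)^{-1}$. By \eqref{gauge}, for $\frac14\le r\le2$,
$$|d(A^1+r\om,t)|\lesssim|\bar A|+|\bar R|+|\bar w| .$$
Hence \eqref{u1} bounds the $L^2$ norm of $d$ on $\{\frac12\le|x-z|\le1\}\times(0,T')$ by $C\sqrt{T'}\zeta$. Using the definition of $\zeta$ on the remaining set, we get
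$$\|d\|_{L^2(B_{1/2}(x)\times(0,T'))}\lesssim\sqrt{T'}\,\zeta\qquad\text{whenever }\dist(x,Z)\ge1 .$$

On these cylinders $d$ solves a linear system $d_t-\Delta d=M_1\na d+M_0d$ with bounded coefficients and $d(0)=0$. Extend $d$ by zero to negative times. Interior parabolic estimates, whose constants do not depend on $T'$, give $\zeta\lesssim\sqrt{T'}\zeta$.

So $\zeta=0$ if $c$ is small. Then \eqref{u1} shows that $\bar q=0$. Hence $\bar A$, $\bar R$ and $\bar w$ vanish, and $u^1=u^2$. \qed

\subsection{Proof of (i): existence}
Let $e_\eps=\frac12|\na u_\eps|^2+\frac1{4\eps^2}(1-|u_\eps|^2)^2$. We use two known facts about \eqref{GL}.

First, by \cite{Chen,CS}, the energies and $\iint|\partial_tu_\eps|^2$ are locally bounded, a subsequence converges weakly to a weak solution $u$, and $2(t_0-t)\int e_\eps G_{z_0}$ is nonincreasing in $t$.

Second, by Lin and Wang \cite{LW02} (see also \cite[Chapter 9]{LWbook}), along a subsequence
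$$e_\eps\,dx\,dt\rightharpoonup(\tfrac12|\na u|^2dx+\nu_t)\,dt .$$
For almost every $t$, the measure $\nu_t$ is $1$-rectifiable. Its multiplicity is almost everywhere a finite sum of energies of nonconstant harmonic maps $\Sp\to\Sp$, and so is at least $4\pi$.

By \eqref{entropy} and monotonicity, for almost every $t<c$,
$$2s\int G_{(x_0,t+s)}\,d\nu_t\le\tfrac32\qquad\text{for all }x_0\text{ and all small }s>0 .$$
If $\nu_t\ne0$, choose a point $x_0$ at which $\nu_t$ has an approximate tangent line. As $s\to0$, the lower limit of the left-hand side is at least $2s\cdot4\pi/(4\pi s)=2$, which is impossible. Hence $\nu_t=0$ for almost every $t$.

It follows that $\na u_\eps\to\na u$ strongly in $L^2_{loc}$ and that the potential term tends to zero. There is no concentration at $t=0$, because the local energies are bounded uniformly in time. The maps $u_\eps$ satisfy \eqref{S1} and \eqref{S2} with $e_\eps$ in place of $\frac12|\na u|^2$, and we may pass to the limit in both. So $u$ is suitable. By (ii), the whole family converges. \qed

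\subsection{Proof of (iii): regularity of the defect curves}
In view of Proposition \ref{structure}, it remains to prove that $a$ is $C^1$ and that the rescaled maps converge. We apply Proposition \ref{compare} to $u(\cdot,\cdot+h)$ and $u$, for small $h>0$.

Let $\vp$ first vanish near $0$. Write the three differences as
$$\bar\beta=\int_t^{t+h}\beta_t,\qquad\bar\Omega=\int_t^{t+h}\Omega_t,\qquad\bar w=\int_t^{t+h}w_t,$$
and substitute them for one factor in each term of $\E_\vp$. The integrations by parts that led to \eqref{ibp} then give
\begin{equation}\label{interp}
\E_\vp(t)\lesssim\int\Big(\int_t^{t+h}\frac{\|q\|}r\,d\tau\Big)\Big(\vp^2\frac{\|\bar q\|}r+|\vp\vp'|\,\|\bar p\|\Big)dr .
\end{equation}
Fix $\chi\in C_c^\infty((0,T))$, and let constants now depend on $\chi$ and $u$. Put
$$X=\iint\chi^2\vp^2\|\bar q\|^2r^{-2},\qquad Y=\iint\chi^2\vp'^2\|\bar p\|^2 .$$
Multiply \eqref{main} by $\chi^2$ and use \eqref{interp} and Lemma \ref{finite}. This gives
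$$X\le CY+Ch(X+Y)^{1/2},\qquad\text{hence}\qquad X\le C(Y+h^2).$$
Remove the cut-off at $r=0$ as before, and take $\vp=1$ on $[0,2]$. Then $Y\le Ch^2$, since $u$ is smooth where $\vp'\ne0$. Letting $h\to0$, we obtain
\begin{equation}\label{qt}
\int_I\int_0^2\|q_t\|^2\frac{dr}{r^2}\,dt<\infty\qquad\text{for every compact interval }I\subset(0,T).
\end{equation}

By \eqref{qt} and Lemma \ref{finite}, the function $V=A_t$ has $V,V_t,V_r,V_{rr}\in L^2((0,2)\times I)$. In one space dimension this makes $V$ continuous up to $r=0$. Since $A(r,t)\to a(t)$ uniformly, $a$ is $C^1$, with $a'(t)=V(0,t)$.

The same two bounds give $\sup_{t\in I}\int_0^2\|q\|^2r^{-2}dr<\infty$. By the Cauchy--Schwarz inequality, uniformly for $t\in I$,
$$|A-a|\le Cr^{3/2},\qquad|R(r,t)-R(0+,t)|\le Cr^{1/2},\qquad\frac1r\int_{r/4}^{4r}\|w\|^2\le Cr .$$
Thus $u(a(t)+r\,\cdot,t)\to R(0+,t)\om$ in $L^2(\An)$. The bound $|\na u|\lesssim1/|x-a(t)|$ and interior parabolic estimates show that these rescaled maps are bounded in $C^5(\An)$. So they converge in $C^4(\An)$. All these estimates are uniform in $z\in Z$. \qed

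\subsection{Proof of Theorem \ref{T2}}
By (iii), for each $t_1\in(0,T)$ we have $u(t_1)\in\D(\delta_0,\ell_1)$ for some $\ell_1>0$, which can be chosen locally uniformly in $t_1$. The bound $|\na u|\lesssim1/|x-a_z(t)|$ near the defects makes $t\mapsto u(t)$ continuous in $H^1_{loc}$. Hence the restriction of $u$ to $t\ge t_1$ is suitable with datum $u(t_1)$. The same is true of any suitable solution that agrees with $u$ near time $t_1$.

We may therefore restart Theorem \ref{T1} at $t_1$. The new solution agrees with $u$ where both are defined, so the two together form a suitable solution. Let $T^*$ be the supremum of the times reached by finitely many restarts. If $u(t)\in\D(\delta_0,\ell')$, then $t+c\ell'^2\le T^*$ by definition.

Suppose that another suitable solution agrees with $u$ on a maximal interval $[0,t_2)$, and that both are defined beyond $t_2$. Then $t_2>0$ by Theorem \ref{T1}. Restarting at a time $t_1<t_2$ with $t_1+c\ell_1^2>t_2$ gives a contradiction. \qed

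\begin{rem}
The time $T^*$ can be finite. On $\T^3$ we have $\Phi(z_0;0)\le Ct_0^{-1/2}\int|\na u_0|^2$ for $t_0\le1$, with $C$ depending on the torus. If the energy is small, $\Sd$ is therefore empty at time $1$. So $T^*\le1$ for data of small energy with at least one defect.
\end{rem}

\section{Stability and motion: proofs of Theorems \ref{T3} and \ref{T4}}

\subsection{Proof of Theorem \ref{T3}}
By \eqref{S2}, the energies of $u^k(t)$ and the integrals $\iint|u^k_t|^2$ are bounded. After passing to a subsequence, $u^k\rightharpoonup\tilde u$ in $H^1$, with $\tilde u(0)=u_0$ and $u^k(t)\to\tilde u(t)$ in $L^2$ for each $t$.

Fix $0<t_1<t_2<T$. The quantities $\Phi_{u^k}(z_0;0)$ converge to $\Phi_u(z_0;0)$ uniformly for $t_1/2\le t_0\le2$. So for large $k$ the bounds \eqref{entropy} hold for $u^k$ at these centres, with an arbitrarily small loss.

As in Lemma \ref{init}, it follows that $u^k\to\tilde u$ smoothly on compact subsets of $\{0<t\le c_0\varrho^2\}$, and that $|\na\tilde u|\lesssim1/\varrho$ there. Consequently $\tilde u$ satisfies \eqref{short}.

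The proof of Proposition \ref{structure} at a time $t_0\in[t_1,t_2]$ uses \eqref{short} only at times $t\ge t_0/2$. It leaves margins of $\eta/2$ and $\eps(\eta,K)/2$. It therefore applies to $u^k$ for large $k$. Thus, for $t\in[t_1,t_2]$, the map $u^k(t)$ has exactly one singular point $a^k_z(t)$ in each $B_1(z)$, has no others, and satisfies \eqref{close}.

In particular $|\na^ju^k(t)|\lesssim|x-a_z^k(t)|^{-j}$ near the defects, for $j=1,2$. So $u^k(t)$ is precompact in $H^1$, and $u^k(t)\to\tilde u(t)$ in $H^1$ for every $t\in(0,T)$. By dominated convergence, $\na u^k\to\na\tilde u$ in $L^2(\T^3\times(0,T))$.

Hence $\tilde u$ is suitable, and $\tilde u=u$ by Theorem \ref{T1}. Away from the limit points of $a^k_z(t)$ the convergence is locally $C^1$, while $u(t)$ is discontinuous at $a_z(t)$. So $a_z^k(t)\to a_z(t)$. \qed

\subsection{Proof of Theorem \ref{T4}}
The datum lies in $\D(\delta,\ell)$ for every $\ell$, so $T^*=\infty$. By Proposition \ref{structure} and scaling, the variables \eqref{gauge} are defined for all $r>0$ and $t\ge0$. Moreover \eqref{small} holds with $\eta=\eta(\delta)\to0$ as $\delta\to0$.

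At $t=0$ we have $|q|\lesssim\delta$, $|A|\lesssim\delta r$ and $|R-I|\lesssim\delta$. Expanding the condition $\int_{\Sp}w\,d\om=0$ gives
\begin{equation}\label{A0}
A(r,0)=-\frac{3r}{8\pi}\int_{\Sp}Pu_0(r\om)\,d\om+O(\delta^2r).
\end{equation}

Fix $t>0$. We compare $u$ with the hedgehog, for which $q=0$. By scaling, \eqref{main} holds for $\vp$ with any bounded support, and by approximation it holds for $\vp=e^{-r/\sqrt t}$. Since $\vp'^2=\vp^2/t$, Gronwall's inequality gives
\begin{equation}\label{qsmall}
\int_0^t\!\!\int_0^\infty e^{-2r/\sqrt t}\,\|q\|^2\frac{dr}{r^2}\,ds\lesssim\E_\vp(0)\lesssim\delta^2\sqrt t .
\end{equation}

By \eqref{sys} we have $A_t-A_{rr}=N_1$, and $A$ grows at most linearly. Lemma \ref{finite} shows that $A_t$, $A_{rr}$ and $A_r/r$ are square integrable near $r=0$. In particular $A_r(0,s)=0$ for almost every $s$. So the even extension of $A$ solves the inhomogeneous heat equation on $\R$. With $k(r,s)=(\pi s)^{-1/2}e^{-r^2/4s}$, Duhamel's formula reads
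$$a(t)=A(0,t)=\int_0^\infty k(r,t)A(r,0)\,dr+\int_0^t\!\!\int_0^\infty k(r,t-s)N_1(r,s)\,dr\,ds .$$
We have $\int_0^t\int_0^\infty k^2e^{2r/\sqrt t}\,dr\,ds\lesssim\sqrt t$. By \eqref{NL}, \eqref{qsmall} and the Cauchy--Schwarz inequality, the second term is therefore $O(\eta\delta\sqrt t)$. Inserting \eqref{A0} in the first term gives \eqref{law}.

If $u_0$ is homogeneous, then $u(\lambda x,\lambda^2t)$ is a suitable solution with the same datum for every $\lambda>0$. By uniqueness it equals $u$. So $u$ is an expander and $a(t)=b\sqrt t$. The formula for $b$ follows from \eqref{law} and $\int_0^\infty re^{-r^2/4t}dr=2t$. \qed

\end{document}
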